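\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\fgl{\mathfrak{gl}}
\def\fsl{\mathfrak{sl}}
\def\fso{\mathfrak{so}}
\def\fsp{\mathfrak{sp}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cX{\mathcal{X}}
\def\Oreg{\mathcal{O}_{\rm reg}}
\def\pist{\pi_{\rm st}}
\def\hs{\hspace{.2in}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

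\title[Complete Hamiltonian flows and Gelfand-Zeitlin structures]{Complete Hamiltonian Flows and Gelfand-Zeitlin Structures on Semisimple Lie Algebras and Dual Poisson Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex semisimple Lie group with Lie algebra $\g$, and let $G^*$ be its dual for the standard Poisson structure. We show that $\g$ carries a holomorphic integrable system with complete Hamiltonian flows if and only if all its simple factors are classical, and that the same criterion holds for $G^*$. For simple $\g$, we then show that a system with homogeneous algebraic action-angle coordinates, of the kind found by Kostant and Wallach, exists only for $\fsl(n,\CC)$ and $\fso(n,\CC)$. In particular there is none for $\fsp(2n,\CC)$ when $n\geq 3$. The non-existence results do not assume that the system comes from a chain of subalgebras. They are proved by degenerating it to the nilpotent cone and examining it along the subregular orbit.
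\end{abstract}
\maketitle

\section{Introduction}\label{sec-intro}

\subsection{Introduction}\label{subsec-intro}
The solutions of an integrable system usually acquire singularities when time is allowed to be complex. Following \cite{LM}, we say that a holomorphic function $f$ on a complex Poisson manifold has {\it complete Hamiltonian flow} if every integral curve of $H_f=\{f,\cdot\}$ extends to all of $\CC$. Suppose that the largest symplectic leaves have dimension $2m$. An {\it integrable system with complete Hamiltonian flows} is then a family of $m$ such functions which Poisson commute and are functionally independent on one of these leaves. On an affine variety, a flow has {\it property $\cQ$} if the regular functions are quasi-polynomials in time along its integral curves.

The basic example is the complexification of the Gelfand-Zeitlin system of V. Guillemin and S. Sternberg \cite{GS}. It is formed by the coefficients of the characteristic polynomials of the upper left corners of a matrix in $\fgl(n,\CC)$. B. Kostant and N. Wallach proved that its flows are complete \cite{KW1}, and that on a finite cover of a Zariski open set the eigenvalues of the corners generate an algebraic torus action \cite{KW2}. M. Colarusso \cite{Co} extended the completeness and the description of the generic fibers to $\fso(n,\CC)$. For the standard Poisson structure $\pist$ on a complex semisimple group $G$, M. Gekhtman and M. Yakimov \cite{GY} proved that the Kogan-Zelevinsky systems have complete flows when $G=SL(n,\CC)$, and J.-H. Lu and Y. Mi \cite{LM} proved this for all types.

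One would like the theorems of Kostant and Wallach also to hold for all types, both on the Lie algebra $\g\cong\g^*$ and on its nonlinear version, the dual Poisson Lie group $G^*$. Their construction rests on multiplicity-free branching, which among reductive pairs is essentially confined to the linear and orthogonal series \cite{Kr}. For instance, the chain of symplectic Lie algebras gives too few functions \cite[\S2.2]{Co}. This rules out one construction but leaves the question of existence open, and integrable systems of other kinds do exist. A. Mishchenko and A. Fomenko \cite{MF} found polynomial ones on every $\g$. For compact groups, M. Harada \cite{Ha} constructed one in the symplectic case, and B. Hoffman and J. Lane \cite{HL} constructed continuous ones in all types which generate torus actions on dense subsets. X. Tu \cite{Tu} has given analogs of the Gelfand-Zeitlin functions on all minimal nilpotent orbits.

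To ask the question without reference to a construction, we isolate the structure found in \cite{KW2}. Let $r$ be the rank of $\g$, and write $\dim\g=2m+r$.

\begin{definition}\label{de-GZ}
A {\it Gelfand-Zeitlin structure} on $\g$ consists of a lattice $\Lambda$ of rank $m+r$, a finite group $\Gamma\subset GL(\Lambda)$, and a dominant morphism $\Phi:\g\to V/\Gamma$, where $V={\rm Hom}(\Lambda,\CC)$, with the following properties.

1) $\Phi(ty)=t\,\Phi(y)$ for $t\in\CC$ and $y\in\g$, and the algebra $\Phi^*\CC[V]^\Gamma$ is Poisson commutative.

2) There is a non-empty $\Gamma$-stable Zariski open set $V^\circ\subset V$, with free $\Gamma$-action, such that on
\[
\g^\circ=\g\times_{V/\Gamma}V^\circ,
\]
which is \'etale over $\g$, the vector fields $H_z$, $z\in\Lambda$, are the infinitesimal generators of an algebraic action of the torus $\Lambda\otimes\CC^\times$, and this action is transitive on every fiber of $\g^\circ\to V^\circ$.
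\hfill$\diamond$
\end{definition}

For $\fsl(n,\CC)$ and $\fso(n,\CC)$, the lattice is spanned by the eigenvalues of the corners, and $\Gamma$ is the product of the Weyl groups of the corners.

In this paper we determine the types to which each of the two theorems of Kostant and Wallach extends. We prove in Theorem \ref{thm-complete} that
\begin{quote}
{\it $\g$ has a holomorphic integrable system with complete Hamiltonian flows if and only if $G^*$ has one, if and only if every simple factor of $\g$ is of type $A$, $B$, $C$ or $D$.}
\end{quote}
Here the Hamiltonians may be arbitrary entire functions, and nothing is assumed about their fibers or about the growth of their flows. Thus the existence theorem of \cite{LM} for $(G,\pist)$ carries over to the dual group exactly in the classical types. We then prove in Theorem \ref{thm-GZ} that
\begin{quote}
{\it a simple Lie algebra has a Gelfand-Zeitlin structure if and only if it is isomorphic to some $\fsl(n,\CC)$ or $\fso(n,\CC)$.}
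\end{quote}
The Lie algebras $\fsp(2n,\CC)$, $n\geq3$, therefore have integrable systems with complete flows but have no Gelfand-Zeitlin structure.

In the first part of the paper, \S\ref{sec-classical}, we construct the systems in the classical types. We use the method of chains of A. Thimm \cite{Th}, which H. Flaschka and T. Ratiu \cite{FR} applied to the dual of the unitary group. Our chains pass through parabolic subgroups. In the symplectic case this is the device of the intermediate, or odd symplectic, groups \cite{GZ,Pr}, and we claim no novelty for the resulting functions on $\g$. What we add is the construction and the completeness on $G^*$.

In \S\ref{sec-exceptional} we prove non-existence in the exceptional types. We degenerate a given system to $\g$, then to the nilpotent cone, and finally to the subregular Kleinian singularity. The first step takes lowest degree terms, as in the work of Y. Li, Y. Li and J.-H. Lu \cite{LLL} on cluster structures. A limit of complete vector fields need not be complete, so we work with a weaker property which is preserved in limits. The idea that the maximum principle restricts such limits is due to G. Buzzard and J. E. Forn\ae ss \cite{BF} and F. Forstneri\v{c} \cite{Fo}, and that of testing a vector field by its lowest homogeneous part appears in J. Rebelo's theory of semicomplete vector fields \cite{Re}.

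In \S\ref{sec-symplectic} we treat the symplectic Lie algebras. Here the subregular singularity alone gives no contradiction. We show that it forces the existence of a homogeneous function of even degree whose square root defines the double cover of the regular nilpotent orbit, whereas every such function has odd degree. The use of the coordinates $(z,x)$ and of reflection hyperplanes in that section was suggested by the abelianized description of Coulomb branches \cite{BFN}, although no result about Coulomb branches is needed.

\subsection{Further studies}\label{subsec-further}
For exceptional $\g$, our results show that at most $m+r-1$ independent commuting functions can have complete flows. We do not know the exact maximum in general. It would also be interesting to know which non-regular orbits carry integrable systems with complete flows.

In Definition \ref{de-GZ}, the action variables are homogeneous and integral over $\CC[\g]$, as eigenvalues are. Both facts are used in \S\ref{sec-symplectic}. We have not decided whether $\fsp(2n,\CC)$ has a system with torus fibers whose action variables are inhomogeneous or have poles.

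\subsection{Why Kleinian singularities?}\label{subsec-why}
The reason is that very few binary forms can occur as limits of Hamiltonians with complete flows. Let $\xi$ be a holomorphic vector field and $h$ a holomorphic function on a complex manifold $Y$.

\begin{definition}\label{de-disc}
A {\it circular solution} of $\xi$ is a path $\gamma:[0,2\pi]\to Y$ such that
\[
\gamma'(\theta)=\rho\, e^{i\theta}\,\xi(\gamma(\theta))
\]
for some $\rho\in\CC$. The pair $(\xi,h)$ has the {\it disc property} at $y\in Y$ if, for every circular solution with $\gamma(0)=y$, one has $h(\gamma(\theta))=\varphi(e^{i\theta})$ for a function $\varphi$ which is continuous on the closed unit disc and holomorphic in its interior.
\hfill$\diamond$
\end{definition}

A circular solution is an integral curve followed once around a circle in complex time. Hence the disc property holds everywhere if $\xi$ is complete. The property is preserved when $\xi$ and $h$ are multiplied by constants or pulled back by a local biholomorphism.

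\begin{lemma}\label{le-limit}
Let $\xi$ and $h$ be defined on an open set $Y\subset\CC^n$. Let $\xi_j$ and $h_j$ be defined on open sets which contain any given compact subset of $Y$ for large $j$, and suppose that $\xi_j\to\xi$ and $h_j\to h$ locally uniformly on $Y$. If $(\xi_j,h_j)$ has the disc property at $y_j$ and $y_j\to y\in Y$, then $(\xi,h)$ has the disc property at $y$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a circular solution of $\xi$ starting at $y$. By continuous dependence for ordinary differential equations, the circular solution $\gamma_j$ of $\xi_j$ with the same $\rho$ and with $\gamma_j(0)=y_j$ exists for large $j$, and $h_j\circ\gamma_j\to h\circ\gamma$ uniformly. By the maximum principle, the corresponding functions $\varphi_j$ converge uniformly on the closed disc.
\end{proof}

\begin{lemma}\label{le-binary}
Equip $\CC^2$ with the form $dp\wedge dq$. Let $K\subset SL(2,\CC)$ be finite, and let $F(p,q)$ be a non-zero form of degree $d\geq1$. Assume that $(H_F,h)$ has the disc property on $\CC^2\backslash\{0\}$ for all homogeneous $h\in\CC[p,q]^K$. Then $F$ is a power of a linear form or of a non-degenerate quadratic form.
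\end{lemma}

\begin{proof}
If not, some linear factor of $F$ has multiplicity $l$ with $1\leq l<d/2$. After a change of coordinates in $SL(2,\CC)$, we have $F=q^lF_1$ with $F_1(1,0)\neq0$. For small $\sigma\neq0$, the formulas
\[
q/p=\sigma^d,\hs p=\sigma^{-l}F_1(1,\sigma^d)^{-1/d}
\]
define a point $\gamma(\sigma)$ of the curve $F=1$, and $\gamma(\sigma)\to\infty$ as $\sigma\to0$. By Euler's identity, $H_F(q/p)=\pm d/p^2$ on this curve. The time $t$ of the flow thus satisfies
\[
dt=\pm\sigma^{k-1}F_1(1,\sigma^d)^{-2/d}\,d\sigma,\hs k=d-2l>0.
\]
After a change of the local coordinate $\sigma$ we may assume that $t=\sigma^k$. For small $\varepsilon$, the path $\theta\mapsto\gamma(\varepsilon e^{i\theta/k})$ is then a circular solution. The disc property gives $h(\gamma(\sigma))=\varphi(\sigma^k/\varepsilon^k)$ on an arc of the circle $|\sigma|=\varepsilon$, and hence, by the reflection principle, for all $0<|\sigma|<\varepsilon$. So every $K$-invariant polynomial is bounded on $\gamma(\sigma)$ as $\sigma\to0$. This is impossible, because $\CC^2\to\CC^2/K$ is proper.
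\end{proof}

\subsection{Notation}\label{subsec-nota}
Throughout, $G$ is a connected complex semisimple Lie group with Lie algebra $\g$, $(B,B_-)$ is a pair of opposite Borel subgroups, and $T=B\cap B_-$. We identify $\g$ with $\g^*$ by a non-degenerate invariant form and equip it with the Lie-Poisson structure.

Let $\chi:\g\to\CC^r$ be the adjoint quotient, $\cN=\chi^{-1}(0)$ the nilpotent cone, and $\Oreg\subset\cN$ the regular nilpotent orbit. We use the following results of Kostant \cite{Ko}. The map $\chi$ is a submersion at regular elements. Each fiber of $\chi$ is normal and irreducible, and contains a unique regular orbit $\cO$, whose complement has codimension at least two. Thus $\CC[\cO]$ consists of restrictions of polynomials, and for the filtration by degree one has $\gr\CC[\cO]=\CC[\cN]=\CC[\Oreg]$.

The dual Poisson Lie group of $(G,\pist)$ is
\[
G^*=\{(b_+,b_-)\in B\times B_-:\;[b_+]_0[b_-]_0=1\},
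\]
where $[\,\cdot\,]_0$ denotes the component in $T$. For $a\in\g$, let $a^R$ be the right invariant $1$-form on $G^*$ with value $a$ at the identity. Its contraction with the Poisson bivector is the {\it dressing vector field} $v_a$. Up to a sign, the \'etale map
\begin{equation}\label{eq-eta}
\eta:\;G^*\longrightarrow G,\hs \eta(b_+,b_-)=b_-b_+^{-1},
\end{equation}
carries $v_a$ to the infinitesimal conjugation by $a$ (see \cite{STS,LW}). In particular, the generic leaves of $G^*$ have dimension $2m$, and the class functions on $G$ give $r$ independent Casimir functions on $G^*$.

\section{Integrable Systems with Complete Hamiltonian Flows for the Classical Groups}\label{sec-classical}

The Poisson manifold $\g\cong\g^*$, regarded as a vector group, is the dual of $G$ with the zero Poisson structure. We can therefore treat $\g$ and $G^*$ together.

\subsection{Lifting complete flows}\label{subsec-lift}

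\begin{lemma}\label{le-lift}
Let $\varpi:(L,\pi)\to(L',\pi')$ be a surjective Poisson homomorphism of connected complex Poisson Lie groups, with connected kernel $R$. If $f$ has complete Hamiltonian flow on $L'$, then $\varpi^*f$ has complete Hamiltonian flow on $L$.
\end{lemma}

\begin{proof}
Write $l_x$ and $r_x$ for the translations by $x$. For a covector $a$ at the identity of $L'$ and for $k\in R$, let $V_a(k)$ be the contraction of $\pi(k)$ with $\varpi^*a$. It is tangent to $R$, because $\pi'$ vanishes at the identity. The multiplicativity of $\pi$ gives
\[
V_a(kk')=l_kV_a(k')+r_{k'}V_a(k),
\]
so $V_a$ belongs to the Lie algebra of ${\rm Aut}(R)$.

Let $x\in L$, and let $\gamma:\CC\to L'$ be the integral curve of $H_f$ through $\varpi(x)$. Lifting its logarithmic derivative to the Lie algebra of $L$ and integrating, we obtain a holomorphic lift $\sigma:\CC\to L$ of $\gamma$ with $\sigma(0)=x$. Again by multiplicativity, a curve $k(t)\sigma(t)$ with $k(t)\in R$ is an integral curve of $H_{\varpi^*f}$ if and only if
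\[
\dot k=V_{a(t)}(k)+l_k\,u(t).
\]
Here $a(t)$ is the differential of $f\circ r_{\gamma(t)}$ at the identity, and $u=r_{\sigma}^{-1}(H_{\varpi^*f}(\sigma)-\dot\sigma)$ lies in the Lie algebra of $R$. The right hand side is given by an entire curve in the Lie algebra of the Lie group $R\rtimes{\rm Aut}(R)$, which acts on $R$. Such an equation is solved for all $t\in\CC$ by integrating in that group.
\end{proof}

In the next statement, $G^*$ denotes the dual of $G$ for either the standard or the zero Poisson structure.

\begin{proposition}\label{pr-chain}
Let $0=\q_0\subset\q_1\subset\cdots\subset\q_l\subset\g$ be the Lie algebras of Poisson Lie subgroups of $G$, and assume that the connected subgroups $R_j\subset G^*$ with Lie algebras $\q_j^\perp$ are closed. For each $j\geq1$, let $\theta_j$ be a character of $\q_j$ which vanishes on $\q_{j-1}$, and let $\mathcal F_j$ be a set of $R_j$-invariant holomorphic functions on $G^*$ such that
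\[
v_a(f)=\theta_j(a)f,\hs a\in\q_j,\;f\in\mathcal F_j.
\]
Then the functions in $\mathcal F_1\cup\cdots\cup\mathcal F_l$ Poisson commute and have complete Hamiltonian flows.
\end{proposition}

\begin{proof}
The quotient $G^*/R_j$ is a Poisson Lie group with Lie algebra $\q_j^*$, and the projection to it is Poisson. On this quotient, the assumption on $f\in\mathcal F_j$ says that $H_f=-f\,\theta_j^R$, where $\theta_j^R$ is the right invariant vector field defined by $\theta_j\in\q_j^*$. Since $f$ is constant along its own flow, $H_f$ is complete on $G^*/R_j$. By Lemma \ref{le-lift}, it is complete on $G^*$.

From $H_f(f)=0$ we get $\theta_j^R(f)=0$, so any two elements of $\mathcal F_j$ commute. If $i<j$, the differential of $f'\in\mathcal F_i$ is at each point a combination of the forms $a^R$ with $a\in\q_i$. As $v_a(f)=0$ for these $a$, we have $\{f',f\}=0$.
\end{proof}

\subsection{The systems on $\g$ and on $G^*$}\label{subsec-systems}
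Let $G_n$ be $SO(n,\CC)$ or, for even $n$, $Sp(n,\CC)$, defined by an anti-diagonal bilinear form $(\,,\,)$ in the basis $e_1,\ldots,e_n$. Take $B$ and $B_-$ to be the upper and lower triangular subgroups. Let $P_n\supset B$ be the stabilizer of the line $\CC e_1$, and embed $G_{n-2}$ in $P_n$ as the central block. Consider the chain
\begin{equation}\label{eq-chain}
G_n\supset P_n\supset G_{n-2}\supset P_{n-2}\supset\cdots,
\end{equation}
which ends with $P_2$ in the symplectic case and with $P_3$ or $SO(2,\CC)$ in the orthogonal case. The standard cobracket vanishes on the Lie algebra of $T$ and sends a simple root vector $e_{\pm\alpha}$ to a multiple of $h_\alpha\wedge e_{\pm\alpha}$, so \eqref{eq-chain} is a chain of Poisson Lie subgroups.

\begin{notation}\label{nota-minors}
For a $k\times k$ matrix $M$, let $D(u;M)=\det(M-u)$, and let $S(u;M)$ be the minor of $M-u$ obtained by deleting the first row and the last column. The projection $G_n^*\to G_k^*$ takes central blocks, and we let $\eta_k:G_n^*\to G_k$ be its composition with \eqref{eq-eta}. In the linear case, let $\eta_k(X)$ be the central $k\times k$ block of $X\in\g_n$.
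\hfill$\diamond$
\end{notation}

\begin{theorem}\label{thm-classical}
If every simple factor of $\g$ is classical, then $\g$ and $G^*$ have integrable systems of regular functions with complete Hamiltonian flows. On $\g$ the flows have property $\cQ$.
\end{theorem}

\begin{proof}
Such systems can be multiplied and pulled back by finite coverings, so we may assume that $G$ is $G_n$ or $SL(n,\CC)$. Let first $G=G_n$. To the member $G_k$ of \eqref{eq-chain} attach the coefficients of $D(u;\eta_k)$, and to the member $P_k$ attach those of $S(u;\eta_k)$.

{\bf Step 1: commutativity and completeness.} The coefficients of $D(u;\eta_k)$ are Casimir functions on $G_k^*$. The minor $S(u;M)$ is the determinant of the map
\[
e_1^\perp\longrightarrow\CC^k/\CC e_1
\]
induced by $M-u$. Hence conjugation of $M$ by an element of $P_k$ which sends $e_1$ to $te_1$ multiplies $S(u;M)$ by $t^{-2}$. This character is trivial on $G_{k-2}$.

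Let $N_k$ be the unipotent radical of $P_k$. The subgroup of $G_k^*$ with Lie algebra $\p_k^\perp$ is $N_k\times\{1\}$, and it changes $\eta$ by right multiplication by $N_k$. An element $g\in N_k$ preserves $e_1^\perp$, has determinant one there, and satisfies $(g-1)e_1^\perp\subset\CC e_1$. So $Mg-u$ and $(M-u)g$ induce the same map $e_1^\perp\to\CC^k/\CC e_1$, and $S(u;Mg)=S(u;M)$. In the linear case, $S(u;X)$ is similarly unchanged on adding to $X$ an element of the Lie algebra of $N_k$. Proposition \ref{pr-chain} thus applies in both cases.

Let $\p_k'\subset\p_k$ be the annihilator of $e_1$. In the linear case, each of our functions $f$ is a Casimir function on the dual of $\g_k$ or of $\p_k'$. Its gradient is therefore constant along its flow, which is given by $\exp(\pm t\,{\rm ad}\,\nabla f)$ and has property $\cQ$.

{\bf Step 2: independence on $\g$.} Write $X\in\g_n$ in blocks of sizes $1,n-2,1$ as
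\[
X=\begin{pmatrix}a&\ast&c'\\ x&X'&y\\ c&\ast&-a\end{pmatrix}.
\]
The starred blocks are determined by $y$ and $x$, and $c=c'=0$ in the orthogonal case. The functions attached to $G_{n-2}$ and its subgroups depend only on $X'$, and
\[
S(u;X)=\pm D(u;X')\left(c\pm(x,\,(X'-u)^{-1}x)\right).
\]
Take $X'$ diagonal with distinct eigenvalues. The residues of the last factor are non-zero multiples of the products of the coordinates of $x$ that belong to opposite eigenvalues, and its value at infinity is $c$. Hence the coefficients of $S(u;X)$, as functions of $(x,c)$, have generic rank $n/2$ in the symplectic case and $\lfloor(n-1)/2\rfloor$ in the orthogonal case.

The directions $(a,y,c')$ form the orthogonal complement of $\p_n'$. For generic $X$, the gradients of the coefficients of $D(u;X)$ span the Cartan subalgebra which contains $X$. Except for $\fso(2,\CC)$, where $\p_2'=0$, the vector $e_1$ then has a non-zero component in every eigenline of $X$, so this Cartan subalgebra meets $\p_n'$ trivially. The coefficients of $D(u;X)$ thus have generic rank $\lfloor n/2\rfloor$ in the directions $(a,y,c')$.

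The passage from $n-2$ to $n$ therefore adds $n$ independent functions in the symplectic case and $n-1$ in the orthogonal case. These numbers are the increments of $m+r$. By induction our functions have generic rank $m+r$, and $m$ of them can be chosen which are independent on a generic leaf.

{\bf Step 3: independence on $G^*$.} At the point $\exp(\varepsilon(Y_+,Y_-))$ of $G^*$ one has $\eta_k=1+\varepsilon\,\eta_k(X)+O(\varepsilon^2)$, where $X=Y_--Y_+$. As $\varepsilon\to0$, the functions
\[
\varepsilon^{-k}D(1+\varepsilon u;\eta_k)\hs\mbox{and}\hs\varepsilon^{1-k}S(1+\varepsilon u;\eta_k)
\]
converge, locally uniformly in $X$, to $D(u;\eta_k(X))$ and $S(u;\eta_k(X))$. So the generic rank on $G^*$ is also at least $m+r$.

For $G=SL(n,\CC)$, use the chain of block diagonal subgroups with one block of size $k$ followed by $n-k$ blocks of size one. The coefficients of the characteristic polynomial of the upper left $k\times k$ corner of $\eta$, or of $X$, are Casimir functions on the dual of the $k$'th subgroup. They have generic rank $m+r$ on $\g$ by \cite{KW1}, and hence on $G^*$ as in Step 3. We conclude as in Step 1.
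\end{proof}

\section{Degeneration to the Nilpotent Cone and the Exceptional Lie Algebras}\label{sec-exceptional}

\subsection{Admissible algebras}\label{subsec-admissible}

\begin{definition}\label{de-admissible}
Let $Y$ be $\g$ or a regular adjoint orbit. A subalgebra $A\subset\CC[Y]$ is {\it admissible} if it is Poisson commutative and $(H_f,h)$ has the disc property on $Y$ for all $f\in A$ and $h\in\CC[Y]$.
\hfill$\diamond$
\end{definition}

If commuting functions $f_1,\ldots,f_l$ have complete flows, then so does every polynomial $P(f)$ in them. Indeed, $H_{P(f)}=\sum_i(\partial_iP)(f)H_{f_i}$, and the coefficients are constant on the orbits of the joint flow. Commuting regular functions with complete flows therefore generate an admissible algebra.

The algebras that arise from our degenerations need not be finitely generated. We control their size by the following count, which is familiar from the theory of Newton-Okounkov bodies \cite{KK}.

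\begin{lemma}\label{le-growth}
If a subalgebra $A$ of $\CC[\g]$ or of $\CC[\cN]$ has transcendence degree $t$, then its elements of degree at most $d$ form a space of dimension $O(d^t)$.
\end{lemma}

\begin{proof}
Let $\n$ and $\n_-$ be opposite maximal nilpotent subalgebras. The dominant polynomial map $\n_-\times\n\to\cN$, $(x,y)\mapsto e^{{\rm ad}\,x}y$, embeds $\CC[\cN]$ in a polynomial ring and multiplies degrees by at most a constant. So we may assume that $A$ lies in a polynomial ring. Fix a monomial order. Polynomials with linearly independent leading exponents are algebraically independent, so the leading exponents of $A$ lie in a lattice of rank at most $t$. The dimension in question is at most the number of points of size at most $d$ in this lattice.
\end{proof}

\begin{proposition}\label{pr-linearize}
Let $X$ be $\g$ or $G^*$. If $X$ has a holomorphic integrable system with complete Hamiltonian flows, then $\CC[\g]$ has an admissible subalgebra of transcendence degree at least $m+r$.
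\end{proposition}

\begin{proof}
Adding $r$ Casimir functions to the system, we obtain $b=m+r$ functionally independent commuting functions $f_1,\ldots,f_b$ with complete flows. Let $A_0$ be the algebra that they generate. Since $X$ is affine, there is a regular map $X\to\g$ which sends the identity to $0$ and whose differential there is the identification $\g^*\cong\g$. We use it as a chart. In this chart the Poisson structure $\pi$ of $X$ vanishes at $0$, and its linear part is the Lie-Poisson structure.

Let $A\subset\CC[\g]$ be the span of the lowest degree terms of the elements of $A_0$. It is a graded Poisson commutative subalgebra. Let $F\in A$ be the sum of the lowest terms of elements $a_j\in A_0$ of orders $d_j$, let $a_\tau=\sum_j\tau^{-d_j}a_j\in A_0$, and let $\delta_\tau(y)=\tau y$. As $\tau\to0$, we have $\delta_\tau^*a_\tau\to F$, and $\tau\,\delta_\tau^*\pi$ tends to the Lie-Poisson structure. Hence
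\[
\tau\,\delta_\tau^*H_{a_\tau}\longrightarrow H_F
\]
locally uniformly on $\g$. Every $h\in\CC[\g]$ is the pullback by $\delta_\tau$ of a function defined on all of $X$, and $H_{a_\tau}$ is complete. By Lemma \ref{le-limit}, $A$ is admissible.

Let $\Delta$ be a non-zero $b\times b$ minor of the Jacobian matrix of $f=(f_1,\ldots,f_b)$, and let $C=1+\ord_0\Delta$. For any polynomial $P$, the chain rule and Cramer's rule give
\[
\ord_0(\partial_iP)(f)\geq\ord_0P(f)-C.
\]
If $P\neq0$, differentiating until we reach a non-zero constant shows that $\ord_0P(f)\leq C\deg P$. The elements of $A$ of degree at most $Cd$ thus form a space of dimension at least $\binom{d+b}{b}$. Now apply Lemma \ref{le-growth}.
\end{proof}

\begin{proposition}\label{pr-cone}
Let $\cO$ be a regular orbit. If $\CC[\cO]$ has an admissible subalgebra of transcendence degree at least $m$, then so does $\CC[\Oreg]=\CC[\cN]$.
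\end{proposition}

\begin{proof}
Let $A$ be the given algebra, and consider $\gr A\subset\gr\CC[\cO]=\CC[\cN]$. Passing to $\gr A$ preserves the dimension of the space of elements of degree at most $d$. By Lemma \ref{le-growth}, $\gr A$ has transcendence degree at least $m$.

An element of $\gr A$ is the restriction to $\cN$ of a polynomial
\[
F=\lim_{\tau\to0}F_\tau,\hs F_\tau(y)=\sum_j\tau^{d_j}a_j(y/\tau),
\]
where $a_j\in\CC[\g]$ has degree $d_j$ and $a_j|_\cO\in A$. The dilation $\tau\cO\to\cO$ multiplies the Poisson structure by a constant and carries $F_\tau$ to an element of $A$. Hence $(H_{F_\tau},h)$ has the disc property at every point of $\tau\cO$ for all $h\in\CC[\g]$, and any two functions of the form $F_\tau$ commute on $\tau\cO$. Since $\chi$ is a submersion at regular elements, every point of $\Oreg$ is a limit of points of $\tau\cO$ as $\tau\to0$. By Lemma \ref{le-limit}, $\gr A$ is admissible.
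\end{proof}

\subsection{Leading terms along the subregular orbit}\label{subsec-subregular}
Fix a simple factor of $\g$. Let $Z\subset\cN$ be the orbit of the elements which are subregular in that factor and regular in all the others. It has dimension $2m-2$. We use the following theorem of Brieskorn and Slodowy \cite[\S6.2, \S8.4]{Sl}. The intersection $S_0$ of $\cN$ with a Slodowy slice at a point $y_Z\in Z$ is isomorphic to $\CC^2/K$ for a finite group $K\subset SL(2,\CC)$. In the types that concern us, $K$ is as follows:
\[
\begin{array}{c|c|c|c|c}
C_n,\;n\geq3&G_2&F_4,\;E_6&E_7&E_8\\ \hline
\mbox{binary dihedral}&\mbox{quaternion}&\mbox{binary}&\mbox{binary}&\mbox{binary}\\
\mbox{of order }4(n-1)&\mbox{of order }8&\mbox{tetrahedral}&\mbox{octahedral}&\mbox{icosahedral}
\end{array}
\]
Moreover, in type $G_2$ the centralizer of the $\fsl_2$-triple is the symmetric group $S_3$, and it acts on $S_0$ as $K'/K$, where $K'\supset K$ is the binary octahedral group.

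Assume from now on that the chosen factor is in this table. Then $K$ is non-abelian and contains $-1$. It has no semi-invariant linear form, no non-constant invariant of degree less than $4$, and at most three semi-invariant quadratic forms up to scalars. The binary tetrahedral, octahedral and icosahedral groups have no semi-invariant quadratic form.

\begin{notation}\label{nota-in}
Let $U\subset G$ be a smooth irreducible locally closed subvariety such that the map $U\to Z$, $g\mapsto\Ad_gy_Z$, is a submersion. Let
\[
\psi:\;U\times\CC^2\longrightarrow\cN,\hs\psi(g;p,q)=\Ad_g[p,q],
\]
where $[p,q]$ is the image of $(p,q)$ in $S_0$. For non-zero $f\in\CC[\cN]$, let $\ini(f)\in\CC[U]\otimes\CC[p,q]^K$ be the non-zero term of lowest degree in $(p,q)$ of $\psi^*f$, and let $\nu(f)$ be this degree. Thus $f$ vanishes on $Z$ if and only if $\nu(f)>0$, and in that case
\begin{equation}\label{eq-four}
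\nu(f)\geq4.
\end{equation}
\hfill$\diamond$
\end{notation}

Given $g\in U$, choose a submanifold of $U$ through $g$ which maps locally biholomorphically to $Z$, and coordinates $w$ on it centered at $g$. By the transversality of the slice, $\psi$ identifies the quotient by $K$ of a small ball in the coordinates $(w,p,q)$ with a neighborhood of $\Ad_gy_Z$ in $\cN$. We call the ball an {\it orbifold chart} at $g$. Away from $p=q=0$ it maps locally biholomorphically to $\Oreg$. By Hartogs' theorem, the pullback of the symplectic form $\omega$ of $\Oreg$ extends to the ball. The extension is non-degenerate, since its Pfaffian cannot vanish only in codimension two. As it is invariant under $(p,q)\mapsto(-p,-q)$, we have
\begin{equation}\label{eq-chart}
\{w_i,p\}=\{w_i,q\}=0\hs\mbox{and}\hs\{p,q\}\neq0\hs\mbox{along }\;p=q=0.
\end{equation}

\begin{proposition}\label{pr-local}
Let $A\subset\CC[\cN]$ be admissible of transcendence degree at least $m$. Then $A$ contains a non-zero element $f$ which vanishes on $Z$. For any such $f$,
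\[
\ini(f)=c\,Q(p,q)^{\nu(f)/2},
\]
where $c\in\CC[U]$ and $Q$ is a non-degenerate $K$-semi-invariant quadratic form.
\end{proposition}

\begin{proof}
The image of $A$ in $\CC[Z]$ is Poisson commutative, and $Z$ is symplectic of dimension $2m-2$. So the image has transcendence degree at most $m-1$, and $f$ exists.

Let $d=\nu(f)$, and let $g\in U$ be such that the binary form $F=\ini(f)(g;\cdot)$ is non-zero. In an orbifold chart at $g$, the lowest term of the Taylor series of $f$ in all the variables $(w,p,q)$ is $F(p,q)$. Let $\delta_\tau$ be the dilation of the chart by $\tau$. By \eqref{eq-chart}, $\tau^{2-d}\delta_\tau^*H_f$ converges as $\tau\to0$ to a non-zero multiple of the vector field $H_F$ on the factor $\CC^2$.

Let $h\in\CC[p,q]^K$ be homogeneous of degree $k$. It defines a holomorphic germ on $\cN$ at $\Ad_gy_Z$, which extends to a germ on $\g$. The Taylor polynomial of degree $k$ of the extension is an element $\tilde h\in\CC[\cN]$ with $\tau^{-k}\delta_\tau^*\tilde h\to h$. By Lemma \ref{le-limit}, applied on the set $(p,q)\neq0$, the pair $(H_F,h)$ has the disc property on $\CC^2\backslash\{0\}$.

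By Lemma \ref{le-binary}, $F$ is a power of a linear form or of a non-degenerate quadratic form. This form is semi-invariant under $K$, so it is quadratic, and there are only finitely many choices for it up to scalars. Since $U$ is irreducible, one choice serves for all $g$.
\end{proof}

\begin{proposition}\label{pr-exceptional}
If $\g$ has an exceptional simple factor, then every admissible subalgebra of $\CC[\cN]$ has transcendence degree less than $m$.
\end{proposition}

\begin{proof}
Otherwise, apply Proposition \ref{pr-local} to that factor with $U=G$. In types $F_4$, $E_6$, $E_7$ and $E_8$, the form $Q$ cannot exist. In type $G_2$, let $k\in K'$, and let $g_k\in G$ be the corresponding element of $S_3$. Then $\psi(gg_k;p,q)=\psi(g;k(p,q))$, so
\[
c(gg_k)\,Q^{\nu(f)/2}=c(g)\,(Q\circ k)^{\nu(f)/2},\hs g\in G.
\]
Thus $Q$ is semi-invariant under the binary octahedral group, which is again impossible.
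\end{proof}

\subsection{Existence of integrable systems with complete flows}\label{subsec-first-main}
We can now prove the first main result of the paper.

\begin{theorem}\label{thm-complete}
For a complex semisimple Lie algebra $\g$, the following are equivalent:

1) every simple factor of $\g$ is of type $A$, $B$, $C$ or $D$;

2) $\g$ has a polynomial integrable system whose Hamiltonian flows are complete and have property $\cQ$;

3) $\g$ has a holomorphic integrable system with complete Hamiltonian flows;

4) $G^*$ has an integrable system of regular functions with complete Hamiltonian flows;

5) $G^*$ has a holomorphic integrable system with complete Hamiltonian flows;

6) some regular adjoint orbit has an integrable system of regular functions with complete Hamiltonian flows.
\end{theorem}

\begin{proof}
By Theorem \ref{thm-classical}, 1) implies all the other statements. If one of 2)--5) holds, Proposition \ref{pr-linearize} gives an admissible subalgebra of $\CC[\g]$ with $m+r$ algebraically independent elements. Its restriction to a generic orbit, which has codimension $r$, is admissible and has transcendence degree at least $m$. Statement 6) gives such an algebra on a regular orbit directly. In all cases, 1) follows from Proposition \ref{pr-cone} and Proposition \ref{pr-exceptional}.
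\end{proof}

\section{Gelfand-Zeitlin Structures and the Symplectic Lie Algebras}\label{sec-symplectic}

\subsection{Action-angle coordinates on the nilpotent cone}\label{subsec-action-angle}
We first show that the coordinates provided by a Gelfand-Zeitlin structure survive on $\cN$, even if $\Phi(\cN)$ does not meet $V^\circ/\Gamma$.

\begin{proposition}\label{pr-zx}
Assume that $\g$ has a Gelfand-Zeitlin structure. Then there is a finite Galois extension
\[
E=\CC(z_1,\ldots,z_m,x_1,\ldots,x_m)
\]
of $\CC(\cN)$, with Galois group $W$, such that

1) $\{z_i,z_j\}=0$ and $\{z_i,x_j\}=\delta_{ij}x_j$ for the unique extension of the Poisson bracket to $E$;

2) $\CC[\cN]\subset\CC(z)[x_1^{\pm1},\ldots,x_m^{\pm1}]$;

3) $W$ preserves the lattice $\bigoplus_i\ZZ z_i$ and acts faithfully on it;

4) the $z_i$ are integral over $\CC[\cN]$, and every homogeneous element of $\CC[z]^W$ is a homogeneous element of $\CC[\cN]$ of the same degree.
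\end{proposition}

\begin{proof}
{\bf Step 1: a regular orbit.} The variety $\g^\circ$ is irreducible, because it is \'etale over $\g$, the map $\Phi$ is dominant, and the fibers over $V^\circ$ are torus orbits. Let $T_1$ be the quotient of $\Lambda\otimes\CC^\times$ which acts faithfully on $\g^\circ$. A faithful torus action is generically free, so $\dim T_1=m$. After shrinking $V^\circ$ we may assume that $\g^\circ\cong V^\circ\times T_1$.

The sublattice $\Lambda_0=\{z\in\Lambda:H_z=0\}$ is $\Gamma$-stable and has rank $r$. Choose a $\Gamma$-stable complement to $\Lambda_0\otimes\QQ$ in $\Lambda\otimes\QQ$, and let $V=V_0\times V_1$ be the dual decomposition. By means of $z\mapsto H_z$, the cocharacter lattice of $T_1$ is identified with a $\Gamma$-stable lattice in the complement. A basis $z_1,\ldots,z_m$ of it and the dual characters $x_1,\ldots,x_m$ satisfy the relations in 1).

Let $c\in V_0$ be generic. Its stabilizer $\Gamma_1$ acts trivially on $V_0$, hence faithfully on $V_1$. The fiber of $\g^\circ\to V_0$ over $c$ is a connected level set of Casimir functions, and it is symplectic by the relations in 1). It is therefore a $\Gamma_1$-covering of an open subset of a regular orbit $\cO$. Its function field $E_\cO=\CC(z,x)$ has properties 1)--3) with $\cO$ and $\Gamma_1$ in place of $\cN$ and $W$. Moreover, a form $s$ of degree $k$ in $z$ is a root of
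\begin{equation}\label{eq-integral}
\prod_{\gamma\in\Gamma}(u-\gamma s)=u^{|\Gamma|}+a_1u^{|\Gamma|-1}+\cdots+a_{|\Gamma|},
\end{equation}
where $a_j\in\CC[\g]$ is homogeneous of degree $jk$.

{\bf Step 2: the limit.} Fix $y_0\in\cO$, and let
\[
\cX=\{(y,\tau)\in\g\times\CC:\;y\mbox{ is regular and }\chi(y)=\chi(\tau y_0)\}.
\]
This is a smooth family of symplectic manifolds, with fibers $\tau\cO$ for $\tau\neq0$ and $\Oreg$ for $\tau=0$. Dilation identifies $\CC(\cX)$ with $\CC(\cO)(\tau)$. A form $a\in\CC[\g]$ of degree $k$ then becomes $\tau^ka|_\cO$, and the fiberwise bracket becomes $\tau^{-1}$ times that of $\cO$. The valuation $\ord_\tau$ of $\CC(\cX)$ along the special fiber has residue field $\CC(\cN)$.

Adjoin a root $\varsigma$ of $\tau$, and extend this valuation to $E_\cO(\varsigma)$. By Abhyankar's lemma, the order of the root can be chosen so that the extension is unramified over $\CC(\cX)(\varsigma)$. Let $E$ be its residue field. Then $E$ is Galois over $\CC(\cN)$, with group the decomposition group $W\subset\Gamma_1$. Since the extension is unramified, the fiberwise bracket preserves the valuation ring and induces the bracket of $E$.

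By \eqref{eq-integral}, the elements $\tau z_i$ lie in the valuation ring. Multiply each $x_j$ by a power of $\varsigma$ so that it becomes a unit. These $2m$ elements satisfy the relations in 1) for the fiberwise bracket. So do their residues, which we denote again by $z_i$ and $x_j$, and the relations force the residues to be algebraically independent. It follows that the valuation of a polynomial in the $2m$ elements, with coefficients in $\CC(\varsigma)$, is the minimum of the valuations of its coefficients. This shows that $E=\CC(z,x)$ and that 2) holds. Property 3) is inherited from $\Gamma_1$.

Finally, in $E$ a form $s$ of degree $k$ in $z$ is a root of the restriction of \eqref{eq-integral} to $\cN$. If $s$ is $W$-invariant, it lies in $\CC[\cN]$ by normality. The functions $y\mapsto t^{-k}s(ty)$, $t\in\CC^\times$, are roots of the same polynomial, so by continuity they all equal $s$. This proves 4).
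\end{proof}

\begin{notation}\label{nota-monomial}
Set $A=\CC[z]^W\subset\CC[\cN]$ and $V_1={\rm Spec}\,\CC[z]$, and write $\partial_i=\partial/\partial z_i$. A {\it monomial} of exponent $\mu\in\ZZ^m$ is a non-zero element $c(z)x^\mu$ of $E$ with $c\in\CC(z)$. The monomials are the joint eigenvectors of the derivations $H_{z_i}$. Hence $W$ permutes them, and it acts faithfully on their exponents. We are free to change the basis $(z_i)$ of the lattice, changing $(x_j)$ dually.
\hfill$\diamond$
\end{notation}

Let $f\in A$ and $h\in\CC[\cN]$, and let $M$ be the set of exponents which occur in $h$. Then
\begin{equation}\label{eq-ODE}
\prod_{\mu\in M}\Big(H_f-\sum_i\mu_i\,\partial_if\Big)\,h=0.
\end{equation}
The group $W$ permutes the factors, so this is a monic equation with coefficients in $A$. Along an integral curve of $H_f$ it is a linear differential equation with constant coefficients, whose solutions are entire. We have proved the following.

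\begin{lemma}\label{le-A-admissible}
The algebra $A$ is admissible and has transcendence degree $m$.
\end{lemma}

\subsection{Divisors and log discrepancies}\label{subsec-discrepancy}
By 1) of Proposition \ref{pr-zx}, with a suitable choice of sign for $\omega$, the closed form
\begin{equation}\label{eq-beta}
\beta=\omega-\sum_idz_i\wedge\dlog x_i
\end{equation}
has zero contraction with every $H_{z_i}=x_i\,\partial/\partial x_i$. It is thus a rational $2$-form on $V_1$, and $\omega^m$ is a constant multiple of
\[
\Omega=dz_1\wedge\cdots\wedge dz_m\wedge\dlog x_1\wedge\cdots\wedge\dlog x_m.
\]
A {\it divisorial valuation} is one of the form $v=c\ord_D$, where $c>0$ and $D$ is a prime divisor on a normal model of the field. Its {\it log discrepancy} is $a(v)=c\,(1+\ord_D\Omega)$. By the ramification formula, $a(v)$ is unchanged when $v$ is extended or restricted along a finite field extension. A wedge product of logarithmic differentials has at most a simple pole along $D$. Therefore
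\begin{equation}\label{eq-log}
\dlog y_1\wedge\cdots\wedge\dlog y_{2m}=\varphi\,\Omega\hs\Longrightarrow\hs v(\varphi)\geq-a(v).
\end{equation}

Let $\widetilde\cN$ be the normalization of $\cN$ in $E$. The $z_i$ define a $W$-equivariant morphism $\widetilde\cN\to V_1$.

\begin{lemma}\label{le-no-contraction}
The image in $V_1$ of a prime divisor $D\subset\widetilde\cN$ has codimension at most one.
\end{lemma}

\begin{proof}
Let $v=\ord_D$. The inertia group of $D$ is cyclic. Let $e$ be its order and $\gamma$ a generator. There is a primitive $e$'th root of unity $\zeta$ such that $\gamma(y)/y$ takes the constant value $\zeta^{v(y)}$ on $D$ for every $y\in E^\times$. Since $\Omega$ is regular and nowhere zero on $\Oreg$, we have $a(v)=e$.

Let $\Sigma$ be the closure of the image of $D$, and let $k$ be its codimension. It lies in the fixed subspace of $\gamma$. We can thus choose eigenvectors $w_1,\ldots,w_m\in\CC[z]$ of $\gamma$ which are local coordinates at a general point of $\Sigma$, such that $\Sigma$ is given there by $w_1=\cdots=w_k=0$ and $w_{k+1},\ldots,w_m$ are invariant. Their Jacobian determinant $J$ has $v(J)=0$. Applying \eqref{eq-log} to $(w,x)$ gives $e\geq\sum_{i\leq k}v(w_i)\geq k$, which settles the case $e=1$.

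Let $e>1$. As $\gamma$ is an integer matrix of finite order, the list of the eigenvalues $\zeta^{v(w_i)}$, $i\leq k$, is stable under inversion. Each $v(w_i)$ in this list is positive, so
\[
\sum_{i\leq k}v(w_i)\geq ke/2.
\]
Choose an exponent $\lambda$ which is not fixed by $\gamma$. Then $y=\gamma(x^\lambda)/x^\lambda$ is a monomial whose exponent $\mu$ has some $\mu_j\neq0$, and $y$ takes a constant value $\kappa\neq0$ on $D$. Apply \eqref{eq-log} to $(w,x)$ with $x_j$ replaced by $y-\kappa$. Here $\varphi=\mu_jJy/((y-\kappa)w_1\cdots w_m)$, so
\[
e\geq v(y-\kappa)+\sum_{i\leq k}v(w_i)>ke/2.
\]
Thus $k\leq1$.
\end{proof}

\subsection{The action variable attached to the subregular orbit}\label{subsec-z1}
Let now $\g=\fsp(2n,\CC)$ with $n\geq3$, and continue to assume that $\g$ has a Gelfand-Zeitlin structure. In Notation \ref{nota-in}, take $U$ \'etale over $Z$. Then $\psi$ is dominant and generically finite, and $\nu$ is the order along the exceptional divisor of the blow-up of $U\times\{0\}$ in $U\times\CC^2$. Extend $\nu$ to a finite extension of $\CC(U\times\CC^2)$ which contains $E$. Since $\psi^*\omega$ is regular and non-degenerate along $U\times\{0\}$, we have
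\[
a(\nu)=2.
\]

\begin{lemma}\label{le-z1}
The basis $(z_i)$ can be chosen so that

1) $\nu=2\ord_{z_1}$ on $\CC(z)$;

2) $W$ contains a reflection $\sigma$ in the hyperplane $\Sigma=\{z_1=0\}$, with $\sigma z_1=-z_1$;

3) $\nu(\sum_\mu c_\mu x^\mu)=\min_\mu\nu(c_\mu x^\mu)$ for every finite sum with $c_\mu\in\CC(z)$.
\end{lemma}

\begin{proof}
By Lemma \ref{le-A-admissible} and Proposition \ref{pr-local}, there is $f\in A$ with $d=\nu(f)>0$ and $\ini(f)=c\,Q^{d/2}$. We claim that
\begin{equation}\label{eq-frequency}
\nu(\partial_if)\leq d-2\hs\mbox{for some }i.
\end{equation}
By \eqref{eq-chart}, $H_f$ raises $\nu$ by at least $d-2$. On leading terms it acts by $Q^{d/2-1}H_Q$ times a non-zero function on $U$, where $H_Q$ acts on the variables $(p,q)$. Suppose that \eqref{eq-frequency} fails. Then \eqref{eq-ODE} shows that, for each non-zero $h\in\CC[\cN]$, a power of this operator annihilates $\ini(h)$. But $H_Q$ is diagonalizable on $\CC[p,q]$ with kernel $\CC[Q]$, so $\ini(h)$ is a power of $Q$ times a function on $U$. The residue field of $\nu$ on $\CC(\cN)$ is then contained in $\CC(U)$. This is absurd, since the residue field has transcendence degree $2m-1$ and $\dim U=2m-2$. So \eqref{eq-frequency} holds, say for $i=1$.

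The $z_i$ are integral over $\CC[\cN]$, so $\nu$ has a center $\Sigma\subset V_1$, and $\Sigma\neq V_1$ because $\nu(f)>0$. Choose constants $c_i$ with $\nu(z_i-c_i)=0$. Suppose that $\Sigma$ is not a hypersurface. Then some non-zero $y\in\CC[z_2,\ldots,z_m]$ has $\nu(y)>0$. If $y$ has minimal degree, one of its derivatives, say $\partial_2y$, has valuation zero. Applying \eqref{eq-log} to $(f,y,z_3-c_3,\ldots,z_m-c_m,x)$, we get
\[
\nu(\partial_1f)-d-\nu(y)\geq-2,
\]
contrary to \eqref{eq-frequency}. Thus $\Sigma$ is a hypersurface, and $\nu=l\ord_\Sigma$ on $\CC(z)$ for some $l>0$.

From $\nu(\partial_1f)\geq d-l$ we get $l\geq2$. An irreducible equation $y$ of $\Sigma$ has $\nu(\partial_iy)=0$ for some $i$. Applying \eqref{eq-log} to $y$, the $z_j-c_j$ with $j\neq i$, and $x$, we get $l\leq2$. Hence $l=2$.

If $V_1\to V_1/W$ were unramified along $\Sigma$, some element of $A$ would have valuation $2$, contrary to \eqref{eq-four}. So $\Sigma$ is fixed pointwise by some $\sigma\neq1$ in $W$. Being a lattice automorphism of finite order, $\sigma$ is a reflection of order two, and $\Sigma$ is a rational hyperplane. Choose the basis so that $\Sigma=\{z_1=0\}$. This gives 1) and 2).

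For $P\in E^\times$, apply \eqref{eq-log} to $(z,x)$ with $x_j$ replaced by $P$. Since $\nu(z_1\cdots z_m)=2$, we obtain $\nu(H_{z_j}P)\geq\nu(P)$. Each term of $P=\sum_\mu c_\mu x^\mu$ is obtained from $P$ by applying a polynomial in the $H_{z_j}$ with constant coefficients. This proves 3).
\end{proof}

\begin{lemma}\label{le-unramified}
The map $\widetilde\cN\to\cN$ is unramified along every prime divisor $D$ on which $z_1$ vanishes.
\end{lemma}

\begin{proof}
By Lemma \ref{le-no-contraction}, $D$ dominates $\Sigma$. Let $v$ be the multiple of $\ord_D$ with $v(z_1)=2$, so that $v=\nu$ on $\CC(z)$. We first show that
\begin{equation}\label{eq-agree}
v(x_i)=\nu(x_i),\hs i=2,\ldots,m.
\end{equation}
Each of $v$ and $\nu$ is a multiple of the order along a prime divisor $D'$, on a normal model of a finite extension of $E$, such that $D'$ dominates $\Sigma$ and $\omega$ is regular at the generic point of $D'$. At that point, $\dlog z_1,dz_2,\ldots,dz_m$ are part of a basis of the $1$-forms with logarithmic poles along $D'$. By \eqref{eq-beta}, $\beta$ has logarithmic poles along $D'$, and hence also along $\Sigma$. Taking residues along $D'$ in \eqref{eq-beta}, we get
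\[
{\rm Res}_\Sigma\,\beta=\sum_{i\geq2}\frac{\ord_{D'}(x_i)}{\ord_{D'}(z_1)}\,dz_i.
\]
The left hand side does not depend on $D'$, which proves \eqref{eq-agree}.

Suppose that the map is ramified along $D$. The inertia group of $D$ fixes $\Sigma$ pointwise, so it is $\{1,\sigma\}$, and $v\circ\sigma=v$. Let $y$ be a monomial. Since $\sigma z_1=-z_1$, the monomial $y\,\sigma(y)$ commutes with $z_1$, so it does not involve $x_1$. By \eqref{eq-agree},
\begin{equation}\label{eq-average}
2v(y)=v(y\,\sigma(y))=\nu(y)+\nu(\sigma(y)).
\end{equation}
Now let $h\in\CC[\cN]$ vanish on $Z$, and write it as a sum of monomials with distinct exponents. They are permuted by $\sigma$, and each has $\nu>0$ by 3) of Lemma \ref{le-z1}. By \eqref{eq-average}, each has $v>0$, so $h$ vanishes on $D$. Thus the finite map $\widetilde\cN\to\cN$ sends $D$ into the closure of $Z$, which has codimension two. This is a contradiction.
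\end{proof}

\subsection{Existence of Gelfand-Zeitlin structures}\label{subsec-second-main}
The last ingredient is a parity property of the symplectic nilpotent cone.

\begin{lemma}\label{le-parity}
Let $\g=\fsp(2n,\CC)$. Let $s\in\CC[\cN]$ be non-zero and homogeneous of even degree, and assume that it has even order along every prime divisor of $\cN$. Then $s$ is a square in $\CC[\cN]$.
\end{lemma}

\begin{proof}
The centralizer of a regular nilpotent element $X_0$ in the simply connected group $Sp(2n,\CC)$ is the product of $\{\pm1\}$ and a connected unipotent group. So $\Oreg$ has exactly one connected double cover. A function which has even order along every prime divisor and is not a square defines such a cover by its square root. The product of two such functions is therefore a square in $\CC(\cN)$.

Consider the non-zero function
\[
s_0(X)=(e_1,\,X^{2n-1}e_1),\hs X\in\cN.
\]
The symmetric bilinear form $(\,\cdot\,,X_0^{2n-1}\,\cdot\,)$ has rank one. Hence $g\mapsto s_0(gX_0g^{-1})$ is the square of a regular function on $Sp(2n,\CC)$, and $s_0$ has even order along every prime divisor of $\cN$.

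As $\CC[\cN]$ is a normal graded domain, an element of it which is a square in $\CC(\cN)$ is a square in $\CC[\cN]$, and a non-zero homogeneous element of odd degree is not a square. Both $s_0$ and $ss_0$ have odd degree, so neither is a square. It follows that $s$ is a square.
\end{proof}

We now prove the second main result of the paper.

\begin{theorem}\label{thm-GZ}
A complex simple Lie algebra has a Gelfand-Zeitlin structure if and only if it is isomorphic to $\fsl(n,\CC)$ or $\fso(n,\CC)$ for some $n$.
\end{theorem}

\begin{proof}
For $\fsl(n,\CC)$ and $\fso(n,\CC)$, let $\Lambda$ be spanned by the eigenvalues of the upper left corners, suitably scaled, and let $\Gamma$ be the product of the Weyl groups of the corners. Where the corners are regular semisimple, the flow of an eigenvalue of a corner is conjugation by a cocharacter of the maximal torus which centralizes that corner. These flows thus form an algebraic torus action. It is transitive on the generic fibers by \cite{KW1,KW2} and \cite{Co}.

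If $\g$ is exceptional, a Gelfand-Zeitlin structure is excluded by Lemma \ref{le-A-admissible} and Proposition \ref{pr-exceptional}.

Since $\fsp(2,\CC)\cong\fsl(2,\CC)$ and $\fsp(4,\CC)\cong\fso(5,\CC)$, it remains to consider $\g=\fsp(2n,\CC)$ with $n\geq3$. Suppose that it has a Gelfand-Zeitlin structure, and let $z_1$ be as in Lemma \ref{le-z1}. Write the $W$-orbit of $z_1$ as $\{\pm\ell_1,\ldots,\pm\ell_k\}$, where $\ell_1=z_1$ and no two $\ell_j$ are proportional, and set
\[
s=\ell_1^2\,\ell_2^2\cdots\ell_k^2\in\CC[z]^W.
\]
By Proposition \ref{pr-zx}, $s$ is a homogeneous element of $\CC[\cN]$ of degree $2k$. It is a square in $E$. By Lemma \ref{le-unramified} and $W$-symmetry, $\widetilde\cN\to\cN$ is unramified along every prime divisor on which $s$ vanishes. Hence $s$ has even order along every prime divisor of $\cN$. By Lemma \ref{le-parity}, $s=h^2$ for some $h\in\CC[\cN]$. But $\nu(s)=4$ by 1) of Lemma \ref{le-z1}, so $\nu(h)=2$. This contradicts \eqref{eq-four}.
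\end{proof}

\begin{remark}\label{rk-parity}
The obstruction is visible in the system on $\fsp(2n,\CC)$ constructed in \S\ref{subsec-systems}. The restriction of $S(0;X)$ to $\cN$ is $\pm s_0(X)$. The polynomial $S(u;X)$ is even in $u$, and its roots play the role of the $\pm\ell_j$. It is not monic, however. Its leading coefficient is, up to sign, the linear function $c$, which accounts for the odd degree of $s_0$, and for $n\geq2$ its roots are not integral over $\CC[\g]$.
\hfill$\diamond$
\end{remark}

\begin{thebibliography}{99}

\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II, {\it Adv. Theor. Math. Phys.} {\bf 22} (2018).

\bibitem{BF} G. Buzzard and J. E. Forn\ae ss, Complete holomorphic vector fields and time-$1$ maps, {\it Indiana Univ. Math. J.} {\bf 44} (1995).

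\bibitem{Co} M. Colarusso, The Gelfand-Zeitlin integrable system and its action on generic elements of $\fgl(n)$ and $\fso(n)$, {\it Contemp. Math.} {\bf 491} (2009), arXiv:0811.0835.

\bibitem{FR} H. Flaschka and T. Ratiu, A convexity theorem for Poisson actions of compact Lie groups, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 29} (1996).

\bibitem{Fo} F. Forstneri\v{c}, Limits of complete holomorphic vector fields, {\it Math. Res. Lett.} {\bf 2} (1995).

\bibitem{GY} M. Gekhtman and M. Yakimov, Completeness of determinantal Hamiltonian flows on the matrix affine Poisson space, {\it Lett. Math. Phys.} {\bf 90} (2009).

\bibitem{GZ} I. M. Gelfand and A. Zelevinsky, Models of representations of classical groups and their hidden symmetries, {\it Funct. Anal. Appl.} {\bf 18} (1984).

\bibitem{GS} V. Guillemin and S. Sternberg, The Gelfand-Cetlin system and quantization of the complex flag manifolds, {\it J. Funct. Anal.} {\bf 52} (1983).

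\bibitem{Ha} M. Harada, The symplectic geometry of the Gel'fand-Cetlin-Molev basis for representations of $Sp(2n,\CC)$, {\it J. Symplectic Geom.} {\bf 4} (2006), arXiv:math/0404485.

\bibitem{HL} B. Hoffman and J. Lane, Stratified gradient Hamiltonian vector fields and collective integrable systems, arXiv:2008.13656.

\bibitem{KK} K. Kaveh and A. Khovanskii, Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, {\it Ann. of Math.} {\bf 176} (2012).

\bibitem{Ko} B. Kostant, Lie group representations on polynomial rings, {\it Amer. J. Math.} {\bf 85} (1963).

\bibitem{KW1} B. Kostant and N. Wallach, Gelfand-Zeitlin theory from the perspective of classical mechanics, I, {\it Progr. Math.} {\bf 243} (2006), arXiv:math/0408342.

\bibitem{KW2} B. Kostant and N. Wallach, Gelfand-Zeitlin theory from the perspective of classical mechanics, II, {\it Progr. Math.} {\bf 244} (2006), arXiv:math/0501387.

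\bibitem{Kr} M. Kr\"amer, Multiplicity free subgroups of compact connected Lie groups, {\it Arch. Math.} {\bf 27} (1976).

\bibitem{LLL} Yanpeng Li, Yu Li and J.-H. Lu, Polynomial integrable systems from cluster structures, arXiv:2411.18904.

\bibitem{LM} J.-H. Lu and Y. Mi, Generalized Bruhat cells and completeness of Hamiltonian flows of Kogan-Zelevinsky integrable systems, arXiv:1708.01375.

\bibitem{LW} J.-H. Lu and A. Weinstein, Poisson Lie groups, dressing transformations, and Bruhat decompositions, {\it J. Differential Geom.} {\bf 31} (1990).

\bibitem{MF} A. Mishchenko and A. Fomenko, Euler equations on finite-dimensional Lie groups, {\it Math. USSR Izv.} {\bf 12} (1978).

\bibitem{Pr} R. Proctor, Odd symplectic groups, {\it Invent. Math.} {\bf 92} (1988).

\bibitem{Re} J. Rebelo, Singularit\'es des flots holomorphes, {\it Ann. Inst. Fourier} {\bf 46} (1996).

\bibitem{STS} M. Semenov-Tian-Shansky, Dressing transformations and Poisson group actions, {\it Publ. Res. Inst. Math. Sci.} {\bf 21} (1985).

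\bibitem{Sl} P. Slodowy, {\it Simple Singularities and Simple Algebraic Groups}, Lecture Notes in Math. {\bf 815}, Springer, 1980.

\bibitem{Th} A. Thimm, Integrable geodesic flows on homogeneous spaces, {\it Ergodic Theory Dynam. Systems} {\bf 1} (1981).

\bibitem{Tu} X. Tu, Integrable system on minimal nilpotent orbit, arXiv:2408.13020.

\end{thebibliography}

\end{document}
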